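\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bu}{\mathbf{1}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Skint}{\mathrm{Sk}^{\mathrm{int}}}
\newcommand{\SkAlg}{\mathrm{SkAlg}}
\newcommand{\SkAlgint}{\mathrm{SkAlg}^{\mathrm{int}}}
\newcommand{\SkCat}{\mathrm{SkCat}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\cupp}{\mathrm{cup}}
\newcommand{\capp}{\mathrm{cap}}
\newcommand{\act}{\triangleleft}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
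\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Finite length of skein modules away from roots of unity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $G$-skein module of a compact oriented 3-manifold has finite length over the skein algebra of its boundary. This holds for every connected reductive group $G$, over every field, and at every $q$ which is not a root of unity. For closed manifolds the dimension is at most exponential in the number of tetrahedra. The main step is Bernstein's inequality for internal skein algebras. As an application, the skein category of a closed surface has a compact projective generator.
\end{abstract}

\maketitle

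\section*{Introduction}

The skein module $\Sk_G(M)$ of an oriented 3-manifold $M$ is spanned by ribbon graphs in $M$ colored by representations of the quantum group of $G$, subject to the relations which hold among such graphs in a ball. For $G=\SL_2$ it is the Kauffman bracket skein module of Przytycki \cite{Prz} and Turaev \cite{Tur}. The main theorem of Gunningham, Jordan and Safronov \cite{GJS}, conjectured by Witten, states that $\Sk_G(M)$ is finite-dimensional when $M$ is closed and $q$ is generic. Our main result (Corollary \ref{cor:length} and Theorem \ref{thm:closed}) allows boundary, allows special values of $q$, and gives a bound.

\begin{introthm}\label{thm:A}
Let $G$ be a connected reductive group and $k$ a field, and suppose $q\in k^\times$ is not a root of unity. Let $M$ be a compact connected oriented 3-manifold.
\begin{enumerate}
\item $\Sk_G(M)$ has finite length over $\SkAlg_G(\partial M)$. In particular, it is finitely generated.
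\item If $M$ is closed and has a triangulation with $t$ tetrahedra, then
\[\dim_k\Sk_G(M)\le C_G^{\,t},\]
where the constant $C_G$ does not depend on $M$, $k$ or $q$.
\end{enumerate}
\end{introthm}

Since \cite{GJS}, three papers have strengthened the finiteness theorem for groups of semisimple rank at most one. Belletti and Detcherry \cite{BD} gave a constructive proof for $\SL_2$, which also treats a localization of the skein module when there is boundary. Jordan and Romaidis \cite{JR} proved finite generation over the boundary, conjectured in \cite[Conjecture 3.1]{Det}, for generic $q$ and $G=\mathbf{G}_m,\SL_2,\GL_2$. Most recently, Belletti \cite{Bel} proved for $\SL_2$ that skein modules of closed manifolds, and the localized modules of \cite{BD}, are finite-dimensional at every complex $q$ which is not a root of unity. He bounds the dimension in terms of a Heegaard splitting, and he announces work on finiteness in higher rank. Our proofs use none of these finiteness theorems, but they share a counting device with \cite{Bel}, described below.

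\subsection*{Holonomic modules}

Let $\Sigma$ be a closed oriented surface, possibly disconnected, and let $g$ be the sum of the genera of its components. Remove a disk from each component to get $\Sigma^*$. The internal skein algebra $A=\SkAlgint_G(\Sigma^*)$ of \cite{BZBJ,GJS} is a $q$-analogue of the algebra of differential operators on $G^g$. We call an equivariant $A$-module \emph{holonomic} if it has a filtration of growth $O(n^{g\dim G})$ (Definition \ref{def:hol}). Finite generation is not part of the definition. Three basic theorems on $D$-modules carry over to $A$ (Section \ref{sec:analysis}).

\begin{introthm}\label{thm:B}
Let $G$, $k$ and $q$ be as in Theorem \ref{thm:A}.
\begin{enumerate}
\item Every nonzero equivariant $A$-module has Gelfand--Kirillov dimension at least $g\dim G$.
\item Holonomic modules have finite length as equivariant modules.
\item If $Q'$ and $Q$ are holonomic right and left modules, then $(Q'\otimes_AQ)^{\inv}$ is finite-dimensional.
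\end{enumerate}
\end{introthm}

These results apply to the modules coming from 3-manifolds (Theorem \ref{thm:holonomic}).

\begin{introthm}\label{thm:C}
In the setting of Theorem \ref{thm:A}, suppose $\partial M=\Sigma$ is nonempty. Then the internal skein module $\Skint_G(M)$ is a holonomic $A$-module. In particular it is finitely generated, and each of its nonzero equivariant subquotients has Gelfand--Kirillov dimension $g\dim G$.
\end{introthm}

The case $\Sigma=T^2$ and $G=\SL_2,\GL_2$ of Theorem \ref{thm:B}(1) proves \cite[Conjecture 2]{JR}. Conjecture 1 of that paper asks for its finite generation and holonomicity theorems at every $q$ which is not a root of unity. With holonomicity measured by Gelfand--Kirillov dimension, Theorems \ref{thm:A} and \ref{thm:C} prove this conjecture, and they do so for all $G$.

\subsection*{Proof of Theorem \ref{thm:A}}

At a root of unity, a circle carrying the Kirby color cuts the strands which it encircles \cite{Lic}. Away from roots of unity there is no Kirby color. However, for each $n$ there is a color of size $O(n)$ which cuts all strands of size at most $n$. We use it twice.

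First we place it on the attaching circles of the 2-handles of $M$. This exhibits many independent copies of a piece of $\Skint_G(M)$ inside a piece of the skein module of a handlebody, and so bounds the growth of $\Skint_G(M)$ from above. For $\SL_2$ and closed $M$ this is the ``vacuum operator'' argument of \cite{Bel}. We give a local form of it, which works for all $G$ and gives the exponent $g\dim G$ when there is boundary.

When there is boundary, an upper bound on growth does not by itself give finite generation. So we place the same color on the meridians of the handlebody $\Sigma^*\times[0,1]$. This shows that $A$ has no proper nonzero equivariant two-sided ideal, with linear control on degrees, and a matching lower bound on the growth of all modules follows. The passage from there to finite length is classical for the Weyl algebra, where it is due to Joseph and Bernstein (see \cite[Chapters 9, 10]{Cou}); Bavula \cite{Bav} gave an abstract form of Joseph's argument.

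\subsection*{Further applications}

Taking $M=\Sigma\times[0,1]$ gives a finiteness theorem one categorical level higher (Theorem \ref{thm:generator}).

\begin{introcor}
Let $\Sigma$ be a closed connected oriented surface and suppose $q$ is not a root of unity. Then the free cocompletion of $\SkCat_G(\Sigma)$ has a compact projective generator.
\end{introcor}

For generic $q$ this is a conjecture recorded in \cite[Section 1.1]{Bai}. Its analogue for equivariant $D$-modules is a theorem of Bellamy, Gunningham and Raskin \cite{BGR}.

\subsection*{Outline of the paper}

Section \ref{sec:algebra} constructs the cutting colors. Section \ref{sec:topology} contains their two uses, Theorems \ref{thm:density} and \ref{thm:growth}. Section \ref{sec:analysis} proves Theorem \ref{thm:B}, and Section \ref{sec:applications} proves the remaining results. Section \ref{sec:discussion} describes what is left open.

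\section{Algebra}\label{sec:algebra}

Here we fix conventions on quantum groups and construct a substitute for the Kirby color.

\subsection{Quantum groups}

Let $G$ have weight lattice $\Lambda$, dominant weights $\Lambda^+$, Weyl group $W$ and half-sum of positive roots $\rho$. As in \cite[Section 1.3]{GJS}, the ribbon structure depends on two choices, which we regard as part of the datum $G$. One is a character $\varepsilon\colon\Lambda\to\{\pm1\}$ trivial on the roots. The other is a symmetric form $\langle-,-\rangle\colon\Lambda\times\Lambda\to\frac1d\Z$ extending the symmetrized Cartan matrix.

We take the form to be $W$-invariant and nondegenerate. This is automatic for semisimple $G$ and holds for the usual form for $\GL_N$. Some such condition is needed: for $\mathbf{G}_m$ with the zero form, the skein module of $S^1\times S^2$ is infinite-dimensional.

Throughout, $k$ is a field with a chosen element $q^{1/d}\in k^\times$ which is not a root of unity. Let $\cA=\mathrm{Rep}^{\mathrm{fd}}_q(G)$ be the ribbon category of finite-dimensional representations of the quantum group with weights in $\Lambda$. We use two standard facts; see \cite{APW,Jan} for the first and \cite[Chapter 32]{Lus} for the braiding.
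\begin{itemize}
\item[(Q1)] $\cA$ is semisimple. Its simple objects are $V_\lambda$ for $\lambda\in\Lambda^+$. They have endomorphism ring $k$, and their characters $\operatorname{ch}V_\lambda$ are given by Weyl's formula.
\item[(Q2)] For $\eta\in\Lambda$ let $\theta_\eta\colon k[\Lambda]\to k$ be the homomorphism $e^\mu\mapsto\varepsilon(\mu)q^{\langle\mu,2\eta+2\rho\rangle}$. A $0$-framed meridian colored by $V$, suitably oriented, acts on a strand colored by $V_\lambda$ as the scalar $\theta_\lambda(\operatorname{ch}V)$.
\end{itemize}
Fact (Q2) is the Hopf link formula, obtained by evaluating on a highest weight vector. Reversing the meridian replaces $V_\lambda$ by its dual. By semisimplicity the quantum dimension $[\lambda]$ of $V_\lambda$ is nonzero.

Fix a $W$-invariant Euclidean norm on $\Lambda\otimes\mathbf{R}$. The \emph{size} $|V|$ of $V\in\cA$ is the largest norm of a weight of $V$. Thus
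\[|V_\lambda|=|\lambda|,\qquad |V^*|=|V|,\qquad |V\otimes U|\le|V|+|U|.\]
The function $\dim V_\lambda$ is a polynomial in $\lambda$ whose degree is the number of positive roots, and its top part is positive inside the dominant cone. Comparing with an integral, we find $p_0>0$ such that
\begin{equation}\label{eq:p}
p(n):=\sum_{|\lambda|\le n}(\dim V_\lambda)^2\sim p_0\,n^{\dim G}.
\end{equation}

For a tuple $\lambda\in(\Lambda^+)^r$ put $|\lambda|=\max_a|\lambda_a|$ and $[\lambda]=\prod_a[\lambda_a]$, and let $V_\lambda=V_{\lambda_1}\boxtimes\dots\boxtimes V_{\lambda_r}$. Let $\widehat\cA_r=\mathrm{Rep}_q(G^r)$ be the category of arbitrary direct sums of these objects. A linear functor $F\colon(\cA^{\otimes r})^{\mathrm{op}}\to\mathrm{Vect}$ is represented by the object $\bigoplus_\lambda F(V_\lambda)\otimes V_\lambda$ of $\widehat\cA_r$, and subfunctors correspond to subobjects. For $Q\in\widehat\cA_r$ we write $Q^{\inv}=\Hom(\bu,Q)$. The underlying vector space of $Q$ has dimension
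\begin{equation}\label{eq:dim}
\dim Q=\sum_\lambda\dim V_\lambda\cdot\dim\Hom(V_\lambda,Q).
\end{equation}

\subsection{Cutting colors}

\begin{proposition}\label{prop:omega}
There is an integer $c\ge1$, independent of $k$ and $q$, with the following property. For each $n\ge1$ there is a formal $k$-linear combination $\omega_n$ of objects $V_\kappa$ with $|\kappa|\le cn$ such that
\[\theta_\lambda(\operatorname{ch}\omega_n)=\delta_{\lambda,0}\qquad\text{for all }\lambda\in\Lambda^+\text{ with }|\lambda|\le2n.\]
\end{proposition}

\begin{proof}
Put $v=q^{2/d}$ and $w\cdot\lambda=w(\lambda+\rho)-\rho$. Choose a basis $\{\mu_j\}$ of $\Lambda$ and let $z_j=e^{\mu_j}/\theta_0(e^{\mu_j})$. Then $\theta_\eta(z_j)=v^{m_j(\eta)}$, where $m_j(\eta)=d\langle\mu_j,\eta\rangle\in\Z$. Choose an integer $L$ such that $|m_j(w\cdot\lambda)|\le Ln$ for all $j$, all $w\in W$, all $n\ge1$ and all $|\lambda|\le2n$. Since $v$ is not a root of unity, we may define
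\[\xi=\prod_j\ \prod_{0<|m|\le Ln}\frac{z_j-v^m}{1-v^m}\in k[\Lambda].\]

We have $\theta_0(\xi)=1$. Let $\lambda$ be dominant with $|\lambda|\le2n$, and let $(w,\lambda)\ne(1,0)$. Both $\lambda+\rho$ and $\rho$ are strictly dominant, so $w\cdot\lambda\ne0$. By nondegeneracy some $m_j(w\cdot\lambda)$ is nonzero, and hence $\theta_{w\cdot\lambda}(\xi)=0$. Since $\theta_\lambda(w^{-1}\xi)=\theta_{w\cdot\lambda}(\xi)$, we obtain
\[\theta_\lambda\Big(\sum_{w\in W}w\xi\Big)=\delta_{\lambda,0}.\]

The element $\sum_ww\xi$ is $W$-invariant and is supported on weights of norm at most $cn$, for any $c\ge2L\sum_j|\mu_j|$. The orbit sum of a dominant weight $\mu$ is an integer combination of characters $\operatorname{ch}V_\kappa$ with $\kappa$ in the convex hull of $W\mu$. Therefore $\sum_ww\xi=\operatorname{ch}\omega_n$ for some $\omega_n$ as required.
\end{proof}

\section{Topology}\label{sec:topology}

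Here we filter skein modules by intersections with disks and apply the cutting colors, first in a thickened surface and then on 2-handles. We drop the subscript $G$ and write $I=[0,1]$.

\subsection{Degrees of skeins}

We use the definitions of \cite[Section 2.1]{GJS}. A \emph{labeling} of a surface is a finite set of small disks colored by objects of $\cA$. Labelings are the objects of the skein category, and its morphisms are skeins in the thickened surface. For a labeling $Y$ of $\partial N$ we write $\Sk(N;Y)$ for the relative skein module. A morphism $f\colon Y'\to Y$ of $\SkCat(\partial N)$ sends $x\in\Sk(N;Y)$ to $x\circ f\in\Sk(N;Y')$ by attaching a collar. In a composite $x\circ f\circ f'$, therefore, the layer $f'$ is outermost. If $N$ is a ball, then $\Sk(N;Y)\cong\Hom_\cA(T,\bu)$, where $T$ is the tensor product of the colors of $Y$.

\begin{definition}
Let $D_1,\dots,D_h\subset N$ be disjoint properly embedded disks which miss $Y$. Consider a colored ribbon graph transverse to them, with no coupon on them. Its \emph{$i$-th degree} is the sum of the sizes of the colors at its intersections with $D_i$. For $\bn=(n_1,\dots,n_h)$ let $F_\bn\Sk(N;Y)$ be the span of the graphs whose $i$-th degree is at most $n_i$ for all $i$. We write $F_n$ if all $n_i$ equal $n$.
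\end{definition}

The degrees of a morphism of $\SkCat(\partial N)$ are defined in the same way, using $\partial D_i\times I$. Degrees add under composition.

We will often drag the disks of a labeling, one at a time, along chosen paths and merge those which arrive at the same place. This gives an isomorphism in the skein category, which we call a \emph{slide}. Suppose the moving colors have size at most $n$ and the paths cross $\partial D_i$ a total of $\ell$ times. Then the slide and its inverse have $i$-th degree at most $\ell n$.

\subsection{Cutting and fusion}

Let $\gamma_1,\dots,\gamma_s\subset\partial N$ be disjoint simple closed curves. For each $j$ choose a \emph{bridge}, that is, a short arc crossing $\gamma_j$ once. For $\nu\in(\Lambda^+)^s$ let $X_\nu$ be the labeling with $V_{\nu_j}$ and $V_{\nu_j}^*$ at the two ends of the $j$-th bridge. Untwisted ribbons lying over the bridges give morphisms
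\[\cupp_\nu\colon\varnothing\to X_\nu,\qquad\capp_\nu\colon X_\nu\to\varnothing.\]
Let $\Omega_n$ be the link $\bigcup_j\gamma_j\times\{\frac12\}$, with the surface framing and with every component colored by $\omega_n$. We extend these morphisms by vertical strands over any other labeled disks. Below, $Y$ is disjoint from the curves and the bridges.

\begin{lemma}[Cutting]\label{lem:cut}
Let $|\mu|,|\nu|\le n$ and $x\in\Sk(N;Y\sqcup X_\nu)$.
\begin{enumerate}
\item Let $M$ be obtained from $N$ by attaching thin 2-handles along the $\gamma_j$, and let $\pi$ be the map on skein modules induced by $N\subset M$. Then
\[\pi(x\circ\Omega_n\circ\cupp_\nu\circ\capp_\mu)=\delta_{\mu,\nu}[\nu]^{-1}\pi(x).\]
\item Suppose the $\gamma_j$ bound disjoint properly embedded disks in $N$, and $x$ is a combination of graphs missing these disks. Then
\[x\circ\cupp_\nu\circ\capp_\mu\circ\Omega_n=\delta_{\mu,\nu}[\nu]^{-1}x.\]
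\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the $j$-th component of $\Omega_n$ bounds a disk compatible with its framing. In (1) the disk runs outwards through the collar and then across the core of the 2-handle. In (2) it runs inwards through the collar and then across the given disk. These disks are disjoint. The $j$-th one meets the rest of the graph only in the two ribbons over the $j$-th bridge, which cross it in opposite directions.

So the $j$-th component acts as an endomorphism of $V_{\nu_j}\otimes V_{\mu_j}^*$. Every simple summand of this object has size at most $2n$. By (Q2) and Proposition \ref{prop:omega}, the endomorphism is the projection onto the invariants. It is zero if $\mu_j\ne\nu_j$, and it is $[\nu_j]^{-1}\coev\circ\ev$ otherwise. Inserting $\coev\circ\ev$ cuts the two ribbons and joins them to each other on either side of the disk. Doing this for all $j$ turns $\cupp_\nu\circ\capp_\nu$ into the identity of $X_\nu$.
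\end{proof}

\begin{lemma}[Fusion]\label{lem:fusion}
Let $N_0$ be the complement in $N$ of thin neighborhoods of $D_1,\dots,D_h$, and choose bridges across the curves $\partial D_i$. Then $F_\bn\Sk(N;Y)$ is the image of the map
\[\bigoplus_{\mu:\ |\mu_i|\le n_i}\Sk(N_0;Y\sqcup X_\mu)\longrightarrow\Sk(N;Y),\qquad(x_\mu)\mapsto\sum_\mu x_\mu\circ\cupp_\mu.\]
\end{lemma}

\begin{proof}
The image lies in $F_\bn$. Conversely, take a graph with degrees at most $\bn$. The tensor product of the colors crossing $D_i$ has size at most $n_i$, so its identity is a sum of morphisms factoring through objects $V_{\mu_i}$ with $|\mu_i|\le n_i$. Insert this sum. In each term a single ribbon crosses $D_i$, and we move it under the bridge.
\end{proof}

\subsection{Internal skein algebras}\label{sec:internal}

Let $\Sigma$ be a closed oriented surface with $r$ components and total genus $g$. Let $\Sigma^*$ be the complement of an open disk in each component. We recall the constructions of \cite[Section 2.4]{GJS}, applied to every component.

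Fix a collar of $\partial\Sigma^*$ and a disk, called a \emph{gate}, in each of its components. The category $\cA^{\otimes r}$ acts on $\SkCat(\Sigma^*)$ on the right: $f\act U$ is obtained by pushing $f$ off the collar and adding vertical strands colored by $U$ at the gates. Put $\cP(V)=\varnothing\act V$. We identify $\cP(V)\act U$ with $\cP(V\otimes U)$ by merging disks near the gates.

The \emph{internal skein algebra} $A=\SkAlgint(\Sigma^*)\in\widehat\cA_r$ is defined by
\[\Hom(V,A)=\Hom_{\SkCat(\Sigma^*)}(\cP(V),\varnothing).\]
The product of $f\colon V\to A$ and $u\colon U\to A$ is $f\cdot u=u\circ(f\act U)\colon V\otimes U\to A$. An \emph{equivariant module} is an $A$-module in $\widehat\cA_r$. If $\partial M=\Sigma$, the \emph{internal skein module} is defined by
\[\Hom(U,\Skint(M))=\Sk(M;\cP(U)).\]
It is an equivariant left module, with $f\cdot x=x\circ(f\act U)$.

Choose disjoint arcs $\tau_1,\dots,\tau_{2g}$ which cut each component of $\Sigma^*$ into a disk, stay away from the gates, and meet the collar in radial segments. The disks $\tau_i\times I\subset\Sigma^*\times I$ define degrees on the morphisms of $\SkCat(\Sigma^*)$, and the action $\act$ preserves these degrees. Define $A_n\subset A$ by
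\[\Hom(V,A_n)=F_n\Hom_{\SkCat(\Sigma^*)}(\cP(V),\varnothing).\]
Then $A=\bigcup_nA_n$ and $A_nA_m\subset A_{n+m}$.

Fix loops based at the gates and dual to the arcs $\tau_i$, and call them the \emph{cores}. By Lemma \ref{lem:fusion}, $\Hom(V,A_n)$ is spanned by graphs consisting of a coupon at each gate and one ribbon of size at most $n$ along each core. In particular, $V_\lambda$ occurs in $A_n$ only if $|\lambda|\le4gn$.

The next lemma shows that this filtration computes Gelfand--Kirillov dimensions.

\begin{lemma}\label{lem:generate}
There are integers $n_0,K_0$ with $A_n\subset(A_{n_0})^{K_0n}$ for all $n\ge1$.
\end{lemma}

\begin{proof}
The dominant cone is a finite union of rational simplicial cones. So for some $n_0$, every $\lambda\in\Lambda^+$ with $|\lambda|\le n$ is a sum of $O(n)$ dominant weights of norm at most $n_0$, and $V_\lambda$ is a summand of the corresponding tensor product. Hence $\Hom(V,A_n)$ is spanned by graphs with a coupon at each gate and $O(n)$ ribbons of size at most $n_0$, each parallel to a core. Each ribbon by itself is a morphism to $A_{n_0}$. The product of these morphisms differs from the union of the ribbons by framed braids at the gates. These are invertible and can be absorbed into the coupons.
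\end{proof}

\subsection{A density theorem}

Put $C=8gc+1$.

\begin{theorem}\label{thm:density}
Let $n\ge1$.
\begin{enumerate}
\item We have $\dim A_n=p(n)^{2g}$.
\item Let $V\in\widehat\cA_r$ be simple and let $\varphi$ be a linear functional on $\Hom(V,A_n)$. There is an invariant element $e=\sum e'\otimes e''\otimes e'''$ of $A_{Cn}\otimes V\otimes A_{Cn}$ such that
\[\sum e'f(e'')e'''=\varphi(f)\cdot1\qquad\text{for all }f\in\Hom(V,A_n).\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\tau_i'$ be a parallel copy of $\tau_i$, and let $\Sigma_0\subset\Sigma^*$ be the complement of thin strips containing $\tau_i\cup\tau_i'$. It is a union of $r$ disks. Choose a bridge across each strip, outside the collar, on the source face of $\Sigma^*\times I$. We regard $\cP(V)$ and all morphisms $f\colon\cP(V)\to\varnothing$ as pushed off the collar. Put
\[E_\mu=\Hom_{\SkCat(\Sigma_0)}(\cP(V)\sqcup X_\mu,\varnothing),\qquad\mu\in(\Lambda^+)^{2g}.\]
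Lemma \ref{lem:fusion} gives a surjection
\begin{equation}\label{eq:PW}
\bigoplus_{|\mu|\le n}E_\mu\longrightarrow\Hom(V,A_n),\qquad(f_\mu)\mapsto f=\sum_\mu f_\mu\circ\cupp_\mu.
\end{equation}
By semisimplicity, every functional on $E_\lambda$ has the form $f_\lambda\mapsto f_\lambda\circ b\in k$ for some $b\colon\varnothing\to\cP(V)\sqcup X_\lambda$ in $\SkCat(\Sigma_0)$. Fix such $\lambda$ and $b$, with $|\lambda|\le n$. We will express $f_\lambda\circ b$ in terms of $f$.

\emph{Step 1: cutting.} Apply Lemma \ref{lem:cut}(2) to $N=\Sigma^*\times I$ and the curves $\partial(\tau_i'\times I)$. It says that encircling $f\circ\capp_\lambda$ by these curves, colored by $\omega_n$, gives $[\lambda]^{-1}f_\lambda$.

Expand the colors as a sum over tuples $\kappa\in(\Lambda^+)^{2g}$ with $|\kappa|\le cn$, with coefficients $w_\kappa\in k$. Each encircling curve consists of an arc along $\tau_i'$ near the source face, two vertical segments in the collar, and an arc along $\tau_i'$ near the target face. Let $Z_\kappa$ be the labeling of the collar given by the $4g$ vertical segments. The arcs are morphisms $\iota_\kappa\colon\varnothing\to Z_\kappa$ and $\iota'_\kappa\colon Z_\kappa\to\varnothing$, both of degree zero. Omitting vertical strands from the notation for $\capp_\lambda$ and $\iota_\kappa$, we get
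\[(f_\lambda\circ b)\,\id_\varnothing=[\lambda]\sum_\kappa w_\kappa\ \iota'_\kappa\circ(f\sqcup\id_{Z_\kappa})\circ\capp_\lambda\circ\iota_\kappa\circ b\]
in $\SkCat(\Sigma^*)$.

\emph{Step 2: sliding.} Each component of the collar contains a gate. So there is a slide $\sigma_\kappa\colon Z_\kappa\to\cP(U_\kappa)$ inside the collar in which every disk travels less than one full turn. Each of the $4g$ paths crosses each $\tau_i$ at most twice, so $\sigma_\kappa^{\pm1}$ has degrees at most $8gcn$. Since $f$ lies outside the collar,
\[f\sqcup\id_{Z_\kappa}=\sigma_\kappa^{-1}\circ(f\act U_\kappa)\circ(\id_{\cP(V)}\sqcup\sigma_\kappa).\]
Define
\begin{align*}
u_\kappa&=\iota'_\kappa\circ\sigma_\kappa^{-1}\colon\cP(U_\kappa)\to\varnothing,\\
y_\kappa&=(\id_{\cP(V)}\sqcup\sigma_\kappa)\circ\capp_\lambda\circ\iota_\kappa\circ b\colon\varnothing\to\cP(V\otimes U_\kappa).
\end{align*}
These morphisms do not depend on $f$. Their degrees are at most $8gcn+n=Cn$, and
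\begin{equation}\label{eq:sandwich}
(f_\lambda\circ b)\,\id_\varnothing=[\lambda]\sum_\kappa w_\kappa\ u_\kappa\circ(f\act U_\kappa)\circ y_\kappa.
\end{equation}

\emph{Step 3: proof of (1).} The empty skein is nonzero, because $\Sigma^*\times I$ embeds in a ball. So if $f=0$, then \eqref{eq:sandwich} gives $f_\lambda\circ b=0$ for all $\lambda$ and $b$, and every $f_\lambda$ vanishes. Thus \eqref{eq:PW} is an isomorphism; this recovers the decomposition of \cite[Theorem 5.14]{BZBJ}. Summing over $V$ with \eqref{eq:dim}, we find
\[\dim A_n=\sum_{|\mu|\le n}\prod_i(\dim V_{\mu_i})^2=p(n)^{2g}.\]

\emph{Step 4: proof of (2).} By linearity we may assume $\varphi(f)=f_\lambda\circ b$. Fix $\kappa$, put $T=V\otimes U_\kappa$, and take duality maps $\ev_\kappa\colon T\otimes T^*\to\bu$ and $\coev_\kappa\colon\bu\to T^*\otimes T$. Let
\[y'_\kappa=\cP(\ev_\kappa)\circ(y_\kappa\act T^*)\colon\cP(T^*)\to\varnothing.\]
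Its degrees are at most $Cn$, so it is a morphism $T^*\to A_{Cn}$. The zigzag identity gives $y_\kappa=(y'_\kappa\act T)\circ\cP(\coev_\kappa)$. By the definition of the product in $A$,
\[u_\kappa\circ(f\act U_\kappa)\circ y_\kappa=(y'_\kappa\cdot f\cdot u_\kappa)\circ\coev_\kappa\]
as morphisms $\bu\to A$. By \eqref{eq:sandwich}, the element
\[e=[\lambda]\sum_\kappa w_\kappa\,(y'_\kappa\otimes\id_V\otimes u_\kappa)\circ\coev_\kappa\colon\bu\to A_{Cn}\otimes V\otimes A_{Cn}\]
has the required property.
\end{proof}

\subsection{Attaching 2-handles}\label{sec:handles}

Let $H$ be a handlebody of genus $h$, with disks $D_1,\dots,D_h$ cutting it into a ball, and put $\alpha_i=\partial D_i$. Let $M$ be obtained by attaching 2-handles along disjoint curves $\beta_1,\dots,\beta_s\subset\partial H$ transverse to the $\alpha_i$. Every compact connected oriented 3-manifold with nonempty boundary has this form.

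Let $S\subset\partial H$ be the complement of the attaching annuli. Its components $S_1,\dots,S_r$ correspond to those of $\partial M$. If $\partial M$ has total genus $g$, then $1-h+s=\chi(M)=\frac12\chi(\partial M)=r-g$. Thus
\begin{equation}\label{eq:euler}
h+(r-1)-s=g.
\end{equation}

Choose a gate in each $S_a$ and a bridge across each $\beta_j$, all away from the $\alpha_i$. Join each end of each bridge to a gate by a path in $S$. Define the following numbers:
\begin{itemize}
\item $\ell_i$ is the number of crossings of $\alpha_i$ with the curves $\beta_j$;
\item $\ell'_i$ is the number of crossings of $\alpha_i$ with the $2s$ paths;
\item $s_a$ is the number of ends of bridges in $S_a$.
\end{itemize}
By general position, $\pi\colon\Sk(H;\cP(V))\to\Sk(M;\cP(V))$ is surjective. So $\Skint(M)$ is the increasing union of the subobjects
\begin{equation}\label{eq:Q}
Q_m=\bigoplus_{|\lambda|\le m}\pi\big(F_m\Sk(H;\cP(V_\lambda))\big)\otimes V_\lambda.
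\end{equation}

\begin{theorem}\label{thm:growth}
For all $m\ge0$ and $n\ge1$,
\[p(n)^s\dim Q_m\le\prod_{i=1}^hp\big(m+(c\ell_i+\ell'_i)n\big)\prod_{a=2}^rp(m+s_an).\]
\end{theorem}

\begin{proof}
Put $n_i=m+(c\ell_i+\ell'_i)n$ and fix $\lambda\in(\Lambda^+)^r$. For $\nu\in(\Lambda^+)^s$ with $|\nu|\le n$, the paths give a slide
\[\sigma_\nu\colon\cP(V_\lambda)\sqcup X_\nu\to\cP(V_\lambda\otimes U_\nu)\]
in $\SkCat(S)$ whose $i$-th degree is at most $\ell'_in$. Here $\dim U_\nu=\prod_j(\dim V_{\nu_j})^2$, and the $a$-th factor of $U_\nu$ has size at most $s_an$. The link $\Omega_n$ on the curves $\beta_j$ has $i$-th degree at most $c\ell_in$, and $\cupp_\nu$ has degree zero. So we have maps
\[F_m\Sk(H;\cP(V_\lambda\otimes U_\nu))\xrightarrow{\ \Phi_\nu\ }F_\bn\Sk(H;\cP(V_\lambda))\xrightarrow{\ \Psi_\mu\ }\Sk(M;\cP(V_\lambda\otimes U_\mu))\]
given by
\[\Phi_\nu(x)=x\circ\sigma_\nu\circ\Omega_n\circ\cupp_\nu,\qquad\Psi_\mu(y)=[\mu]\,\pi(y\circ\capp_\mu)\circ\sigma_\mu^{-1}.\]
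The map $\pi$ commutes with morphisms supported in $S$, so Lemma \ref{lem:cut}(1) gives $\Psi_\mu\Phi_\nu=\delta_{\mu,\nu}\pi$. Hence the dimension of the middle space is at least the sum of the ranks of the maps $\Psi_\nu\Phi_\nu$.

The functor $V\mapsto\pi(F_m\Sk(H;\cP(V)))$ is represented by a subobject of $\Skint(M)$ containing $Q_m$. So the rank of $\Psi_\nu\Phi_\nu$ is at least $\dim\Hom(V_\lambda\otimes U_\nu,Q_m)$, and
\begin{equation}\label{eq:rank}
\sum_{|\nu|\le n}\dim\Hom(V_\lambda,Q_m\otimes U_\nu^*)\le\dim F_\bn\Sk(H;\cP(V_\lambda)).
\end{equation}

Multiply \eqref{eq:rank} by $\dim V_\lambda$ and sum over all $\lambda$ with $|\lambda_a|\le m+s_an$ for each $a$. This range includes every summand of $Q_m\otimes U_\nu^*$. By \eqref{eq:dim}, the left side becomes
\[\sum_{|\nu|\le n}\dim Q_m\dim U_\nu=p(n)^s\dim Q_m.\]
By Lemma \ref{lem:fusion}, the right side of \eqref{eq:rank} is at most
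\[\dim\Hom_\cA(V_{\lambda_1}\otimes\dots\otimes V_{\lambda_r}\otimes T,\bu),\qquad T=\bigotimes_{i=1}^h\ \bigoplus_{|\mu_i|\le n_i}V_{\mu_i}\otimes V_{\mu_i}^*.\]
Multiplying by $\dim V_{\lambda_1}$ and summing over $\lambda_1$ gives at most $\dim T\prod_{a\ge2}\dim V_{\lambda_a}$. The remaining weighted sums give $\dim T\prod_{a\ge2}p(m+s_an)$. Finally, $\dim T=\prod_ip(n_i)$.
\end{proof}

\section{Analysis}\label{sec:analysis}

Here we deduce Theorem \ref{thm:B} from the density theorem. We keep the notation of Section \ref{sec:internal}.

\subsection{Bernstein's inequality}

\begin{definition}\label{def:hol}
Let $Q$ be an equivariant left $A$-module and $K\ge1$ an integer. A \emph{$K$-filtration} of $Q$ is an increasing sequence of finite-dimensional subobjects $Q_m$, $m\ge0$, with union $Q$, such that $A_nQ_m\subset Q_{m+Kn}$. The module is \emph{holonomic} if, for some $K$, it has a $K$-filtration with $\dim Q_m=O(m^{g\dim G})$. The same definitions apply to right modules.
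\end{definition}

\begin{theorem}\label{thm:bernstein}
Let $Q$ have a $K$-filtration with $Q_m\ne0$. Then for all $n\ge1$,
\[\dim Q_{m+K(C+1)n}\ge p(n)^g.\]
\end{theorem}

\begin{proof}
Put $m'=m+KCn$ and let $J\subset A_n$ be the space of elements which annihilate $Q_{m'}$. It is a subobject, being the kernel of the morphism $A_n\to Q\otimes Q_{m'}^*$ adjoint to the action.

Suppose $J\ne0$. Choose a simple $V$, a nonzero $f\colon V\to J$ and a functional $\varphi$ with $\varphi(f)=1$. Theorem \ref{thm:density}(2) gives $1\in A_{Cn}JA_{Cn}$. Then $Q_m\subset A_{Cn}JQ_{m'}=0$, a contradiction.

So $A_n$ embeds in $\Hom_k(Q_{m'},Q_{m'+Kn})$. By Theorem \ref{thm:density}(1), we get $p(n)^{2g}\le(\dim Q_{m'+Kn})^2$.
\end{proof}

\begin{corollary}\label{cor:GK}
A nonzero equivariant module has Gelfand--Kirillov dimension at least $g\dim G$. Equality holds if the module is holonomic.
\end{corollary}

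\begin{proof}
We have $A_n\subset(A_{n_0})^{K_0n}\subset A_{n_0K_0n}$ by Lemma \ref{lem:generate}. So the Gelfand--Kirillov dimension is the supremum, over finite-dimensional subobjects $E$, of the growth exponent of $\dim A_nE$. For $E\ne0$ the spaces $A_nE$ form a $1$-filtration of $AE$, and the lower bound follows from Theorem \ref{thm:bernstein} and \eqref{eq:p}. In a holonomic module $E$ lies in some $Q_m$, and $A_nE\subset Q_{m+Kn}$ gives the upper bound.
\end{proof}

\subsection{Holonomic modules}

A $K$-filtration induces one on each equivariant subquotient, and the dimensions of the filtered pieces are additive in short exact sequences. In particular, subquotients of holonomic modules are holonomic.

\begin{theorem}\label{thm:length}
A holonomic left module has finite length as an equivariant module, and it is finitely generated over $A$.
\end{theorem}

\begin{proof}
Let $Q$ have a $K$-filtration with $\dim Q_m\le Rm^{g\dim G}$ for $m\ge1$. Consider a chain of equivariant submodules with $L$ nonzero successive quotients. Choose $m$ so that the $m$-th filtered piece of each quotient is nonzero. Applying Theorem \ref{thm:bernstein} to the quotients and adding, we get
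\[L\,p(n)^g\le\dim Q_{m+K(C+1)n}.\]
Let $n\to\infty$. By \eqref{eq:p}, $L\le R\,(K(C+1))^{g\dim G}p_0^{-g}$, and this bound does not depend on the chain. So $Q$ has finite length. In particular the chain of submodules $AQ_m$ stabilizes, and some $Q_m$ generates $Q$.
\end{proof}

The next theorem is a counterpart, at a fixed value of $q$, of the finiteness theorem for tensor products of deformation quantization modules in \cite[Section 3]{GJS}.

\begin{theorem}\label{thm:pairing}
If $Q'$ and $Q$ are holonomic right and left modules, then $(Q'\otimes_AQ)^{\inv}$ is finite-dimensional.
\end{theorem}

\begin{proof}
Choose filtrations as in Definition \ref{def:hol}, with a common $K$. By semisimplicity the projection $\pi\colon(Q'\otimes Q)^{\inv}\to(Q'\otimes_AQ)^{\inv}$ is surjective. So it suffices to bound the dimension of $T_m=\pi((Q'_m\otimes Q_m)^{\inv})$ independently of $m$.

Put $m'=m+KCn$. For a simple $V$ choose a basis $\{f_i\}$ of $\Hom(V,A_n)$. Let $e_i$ be the elements which Theorem \ref{thm:density}(2) attaches to the dual basis. Define
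\[(Q'_m\otimes Q_m)^{\inv}\xrightarrow{\ \Phi_i\ }(Q'_{m'}\otimes V\otimes Q_{m'})^{\inv}\xrightarrow{\ \Psi_j\ }(Q'\otimes_AQ)^{\inv}\]
by restricting the equivariant maps
\[x\otimes y\mapsto\sum xe_i'\otimes e_i''\otimes e_i'''y,\qquad x\otimes z\otimes y\mapsto xf_j(z)\otimes y.\]
Then $\Psi_j\Phi_i=\delta_{i,j}\pi$. Hence $\dim\Hom(V,A_n)\cdot\dim T_m$ is at most the dimension of the middle space, which is the multiplicity of $V^*$ in $Q'_{m'}\otimes Q_{m'}$. Multiplying by $\dim V$ and summing over $V$ gives
\[p(n)^{2g}\dim T_m\le\dim Q'_{m+KCn}\cdot\dim Q_{m+KCn}.\]
As $n\to\infty$, this gives a bound on $\dim T_m$ which does not depend on $m$.
\end{proof}

\section{Applications}\label{sec:applications}

We now compare the upper bound of Theorem \ref{thm:growth} with the lower bound of Theorem \ref{thm:bernstein}. Throughout, $M$ is compact, connected and oriented.

\subsection{Finite length}

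\begin{theorem}\label{thm:holonomic}
If $\Sigma=\partial M$ is nonempty, then $\Skint(M)$ is a holonomic module over $A=\SkAlgint(\Sigma^*)$.
\end{theorem}

\begin{proof}
Present $M$ as in Section \ref{sec:handles}. The surface $\Sigma$ is the union of $S$ and finitely many disks. The choice of $\Sigma^*$ is unique up to isotopy, so we may assume that $\Sigma^*\subset S$, that neighborhoods of the gates miss the $\alpha_i$, and that the cores are transverse to the $\alpha_i$.

Let $K\ge\max(1,4g)$ be at least the total number of crossings of the cores with the $\alpha_i$. Recall that $\Hom(V,A_n)$ is spanned by graphs with coupons at the gates and ribbons of size at most $n$ along the cores. Acting by such a graph raises each degree of a skein in $H$ by at most $Kn$, and the action commutes with $\pi$. Moreover, the summands $V_\lambda$ of $A_n$ have $|\lambda|\le Kn$. So the subobjects $Q_m$ of \eqref{eq:Q} satisfy $A_nQ_m\subset Q_{m+Kn}$.

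Now take $n=m$ in Theorem \ref{thm:growth}. By \eqref{eq:p} and \eqref{eq:euler},
\[\dim Q_m=O\big(m^{(h+r-1-s)\dim G}\big)=O\big(m^{g\dim G}\big).\qedhere\]
\end{proof}

Together with Corollary \ref{cor:GK} and Theorem \ref{thm:length}, this proves Theorem \ref{thm:C}.

\begin{corollary}\label{cor:length}
Suppose $\partial M$ is nonempty. Then the functor $\Sk(M;-)$ has finite length as a module over $\SkCat(\partial M)$. For every labeling $Y$, the module $\Sk(M;Y)$ has finite length over $\operatorname{End}(Y)$. In particular, $\Sk(M)$ has finite length over $\SkAlg(\partial M)=\operatorname{End}(\varnothing)$.
\end{corollary}

\begin{proof}
Restricting a subfunctor of $\Sk(M;-)$ to the objects $\cP(V)$ gives an equivariant submodule of $\Skint(M)$. Every labeling is isomorphic to some $\cP(V)$ by a slide, so restriction preserves strict inclusions. The first claim now follows from Theorems \ref{thm:holonomic} and \ref{thm:length}.

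An $\operatorname{End}(Y)$-submodule $E\subset\Sk(M;Y)$ generates a subfunctor whose value at $Y$ is $E$. So a strict chain of submodules gives a strict chain of subfunctors, and the second claim follows from the first.
\end{proof}

\subsection{Finite-dimensionality}

The next result completes the proof of Theorem \ref{thm:A}, since for closed $M$ finite length means finite dimension. Triangulations need not be simplicial.

\begin{theorem}\label{thm:closed}
Let $M$ be closed, and let $c$ be the constant of Proposition \ref{prop:omega}.
\begin{enumerate}
\item Suppose $M$ has a Heegaard diagram of genus $h$ in which $\alpha_i$ meets the $\beta$-curves in $\ell_i$ points. Then
\[\dim\Sk(M)\le\prod_{i=1}^h\big((c+2h)\max(\ell_i,1)\big)^{\dim G}.\]
\item Suppose $M$ has a triangulation with $t$ tetrahedra. Then
\[\dim\Sk(M)\le(6c+24)^{2t\dim G}.\]
\end{enumerate}
\end{theorem}

\begin{proof}
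Let $M'$ be the complement of $r\ge1$ open balls in $M$, presented as in Section \ref{sec:handles}. Then $g=0$, so $s=h+r-1$. In Theorem \ref{thm:growth}, fix $m$, divide by $p(n)^s$ and let $n\to\infty$. By \eqref{eq:p} we get a bound on $\dim Q_m$ which does not depend on $m$. Since $\Sk(M)$ is a quotient of $\Sk(M')=\Skint(M')^{\inv}$, the same bound holds for it:
\begin{equation}\label{eq:bezout}
\dim\Sk(M)\le\Big(\prod_{i=1}^h(c\ell_i+\ell'_i)\prod_{a=2}^rs_a\Big)^{\dim G}.
\end{equation}

(1) Here $r=1$ and $s=h$. The set $\alpha_i\cap S$ has $\max(\ell_i,1)$ components. Choose each of the $2h$ paths so that it never returns to a region of $S\setminus\bigcup_i\alpha_i$ which it has left. It then crosses each of these components at most once. So $\ell'_i\le2h\max(\ell_i,1)$, and \eqref{eq:bezout} gives the claim.

(2) Let $H$ be a regular neighborhood of the 1-skeleton, and let the $D_i$ be dual to the edges outside a spanning tree. Let the $\beta_j$ be the intersections of $\partial H$ with the triangles. Then $s=2t$, $r=t$ and $h=t+1$. Each $S_a$ is a four-holed sphere inside one tetrahedron, so $s_a=4$.

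The meridians of all the edges cut $S_a$ along six arcs into four hexagons, any two of which are adjacent. So we can choose each path to cross at most one arc. Let $v_i$ be the number of edges of tetrahedra which are identified with the edge dual to $D_i$. Then $\ell_i=v_i$ and $\ell'_i\le4v_i$. Since $\sum_iv_i\le6t$, the inequality of arithmetic and geometric means gives $\prod_iv_i\le6^{t+1}$. So the expression in parentheses in \eqref{eq:bezout} is at most
\[\big(6(c+4)\big)^{t+1}4^{t-1}\le(6c+24)^{2t}.\qedhere\]
\end{proof}

\begin{remark}
The exponential form of (2) cannot be improved. For $\SL_2$ and generic $q$, the connected sum of $j$ copies of $\mathbf{RP}^3$ has skein module of dimension $2^j$ \cite{HP,Prz2}, and it has a triangulation with $O(j)$ tetrahedra. For $\SL_2$ and fixed genus $h\ge2$, the bound (1) has degree $3h$, whereas the bound of \cite{Bel} has degree $3h-3$ in a different intersection count. We do not claim to improve on the latter at fixed genus.
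\end{remark}

\subsection{Generators of skein categories}

\begin{theorem}\label{thm:generator}
Let $\Sigma$ be a closed connected oriented surface. The free cocompletion of $\SkCat(\Sigma)$ has a compact projective generator. Hence it is equivalent to the category of modules over a $k$-algebra.
\end{theorem}

\begin{proof}
The skein category of $\partial(\Sigma\times I)$ is $\SkCat(\Sigma)^{\mathrm{op}}\otimes\SkCat(\Sigma)$, and $\Sk(\Sigma\times I;-)$ is the bimodule $\Hom_{\SkCat(\Sigma)}(-,-)$. By Corollary \ref{cor:length} this bimodule has finite length, so it is generated by finitely many morphisms $f_i\colon Y_i\to Y_i'$. The identity of any labeling $Y$ is then a finite sum of morphisms which factor through the $Y_i$. In the free cocompletion, $Y$ is therefore a retract of a finite direct sum of copies of the $Y_i$. The labelings are compact projective and together they generate, so $\bigoplus_iY_i$ is a compact projective generator.
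\end{proof}

\section{Discussion}\label{sec:discussion}

We end with the limits of these results.

\subsection{Roots of unity}

The hypothesis on $q$ enters through (Q1) and through the denominators in Proposition \ref{prop:omega}. It cannot be dropped: at a root of unity, the Kauffman bracket skein module of a closed manifold can be infinite-dimensional \cite[Theorem 2.1]{DKS}.

\subsection{Dependence on the parameter}

For closed $M$, the dimension of $\Sk_G(M)$ is expected to be the same at all complex $q$ which are not roots of unity \cite[Remark 1.2]{Jor}. We do not prove this. Theorem \ref{thm:closed} shows only that the dimension takes finitely many values as $k$ and $q$ vary.

\subsection{Explicit generators}

Our arguments bound dimensions and lengths, but not the degree in which generators appear. So, unlike \cite{BD}, they do not produce a spanning set of $\Sk_G(M)$. For the same reason they do not identify the labelings $Y_i$ in Theorem \ref{thm:generator}.

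\end{document}
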